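\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{Definition}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Symplectic circle actions with five fixed points]{Symplectic periodic flows with exactly five equilibrium points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact, connected symplectic manifold that carries a symplectic circle action with exactly five fixed points has dimension $4$ or $8$. In dimension $8$ we construct such actions that are not Hamiltonian. We also prove that a non-Hamiltonian action with exactly $k\geq1$ fixed points exists if and only if $k\neq1,3$.
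\end{abstract}

\maketitle

\section{Introduction}

A periodic flow that preserves a symplectic form is a symplectic circle action, and its equilibria are the fixed points. When there are few equilibria, their number alone restricts the flow severely. In this paper we determine which numbers force the flow to be Hamiltonian.

Let $M$ be a compact, connected symplectic manifold of positive dimension with a symplectic circle action. A single fixed point is impossible, and two fixed points require dimension $2$ or $6$ \cite{Ko,PT}. D.~Jang proved that with three fixed points the action is a linear action on $\CP^2$, hence Hamiltonian \cite{J1}. The restriction on the dimension was later extended to almost complex and unitary manifolds \cite{J2,W}. Hamiltonian actions with five fixed points in dimension $8$ have the weights of $\CP^4$, by L.~Godinho and S.~Sabatini \cite{GS} and D.~Jang and S.~Tolman \cite{JT1}. In the other direction, S.~Tolman found a non-Hamiltonian action with $32$ fixed points in dimension $6$ \cite{T}, and D.~Jang and S.~Tolman obtained every even number from $10$ on \cite{JT2}.

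We extend the theorem of \cite{J1} to five fixed points. The dimension is again at most that of the projective space with the same number of fixed points. However, there is now a two-parameter family of non-Hamiltonian actions. These are neither products nor blow-ups at a fixed point, since five is prime and an action in dimension $8$ with a fixed point has at least four. The same construction fills in all the remaining numbers of fixed points.

The bound on the dimension combines localization, used as in \cite{PT,LL,W}, with the Adams--Atiyah argument for the Hopf invariant \cite{AA}. It includes a short proof of the theorem of \cite{J1}. The examples are flat symplectic bundles over a surface with boundary, in the spirit of \cite{Th}, closed up by caps. The caps are symplectic versions of D.~Mumford's toric degenerations \cite{Mu}. The untwisted $6$-dimensional ones have complex counterparts in L.~Alp\"oge's complex structure on $S^6$ and its variants \cite{E,V}. To reach five fixed points, we twist the degeneration by a flat sphere bundle and enlarge the sphere until a flip replaces a $\CP^1$ by a $\CP^2$.

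Recall that a symplectic circle action on $(M,\omega)$ with generating vector field $X$ is \emph{Hamiltonian} if the closed form $\iota_X\omega$ is exact. Our results are the following.

\begin{theo}\label{t11}
Suppose that a symplectic circle action on a compact, connected symplectic manifold $M$ has exactly three or exactly five fixed points. Then one of the following holds.
\begin{enumerate}
\item $M$ is a symplectic toric $4$-manifold and the circle acts through the torus. If there are three fixed points, $M$ is $\CP^2$.
\item There are five fixed points, $\dim M=8$, the action is Hamiltonian, and the weights are those of a linear action on $\CP^4$.
\item There are five fixed points, $\dim M=8$, the action is not Hamiltonian, and the fixed points have $1,2,2,2,3$ negative weights.
\end{enumerate}
The third case occurs: for any distinct positive integers $a$ and $b$ there is such an action with weights
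\begin{equation}\label{weights}
\begin{gathered}
\{a,2a,b-a,-a-b\},\qquad \{-a,-2a,a-b,a+b\},\\
\{b,2b,a-b,-a-b\},\qquad \{-b,-2b,b-a,a+b\},\\
\{a,-a,b,-b\}.
\end{gathered}
\end{equation}
\end{theo}

\begin{proof}
The three cases are Proposition \ref{p41} below, and the examples are Proposition \ref{p81}.
\end{proof}

\begin{theo}\label{t12}
Let $k$ be a positive integer. Some compact, connected symplectic manifold $M$ has a non-Hamiltonian symplectic circle action with exactly $k$ fixed points if and only if $k\neq1,3$. For $\dim M\leq10$, the possibilities are exactly these:
\begin{enumerate}
\item $\dim M=6$ and $k$ is even;
\item $\dim M=8$ and $k\geq4$;
\item $\dim M=10$ and $k\geq6$ is even.
\end{enumerate}
\end{theo}

\begin{proof}
The conditions are necessary by Theorems \ref{t11}, \ref{t22}, \ref{t23}, and \ref{t24}.

Proposition \ref{p71} gives an example $M_0$ of dimension $6$ with two fixed points, one of which has weights $\{2,1,-3\}$. In dimension $8$ we have $M_0\times S^2$ with four fixed points, where $S^2$ rotates with speed $4$. We also have the example of Proposition \ref{p81} with five, and that of Proposition \ref{p71} with six. Each of these has a fixed point with distinct weights, so Lemma \ref{l25} gives (1) and (2). By the same lemma, blow-ups of $\CP^2$ have actions with any number $j\geq3$ of fixed points. Their products with $M_0$ give (3).
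\end{proof}

We do not determine whether weights other than \eqref{weights} occur in case (3) of Theorem \ref{t11}, nor the exact list of values of $k$ in each dimension above $10$.

\section{Background and notation}

Let the circle act symplectically on a compact, connected symplectic manifold $M$ of dimension $2n>0$ with exactly $k$ fixed points, $0<k<\infty$. An invariant compatible almost complex structure gives Chern classes $c_i$, and $n$ non-zero weights at each fixed point $p$. Let $e_p$ be the product of these weights, and let $N_i$ be the number of fixed points with $i$ negative weights.

We give $c_i$ degree $i$. For a polynomial $f$ in the $c_i$, let $f(p)$ be its value when $c_i$ is replaced by the $i$-th elementary symmetric function of the weights at $p$.

\begin{theo}[Localization \cite{AB,BV}]\label{t21}
Let $f$ be homogeneous. The sum $\sum_p f(p)/e_p$ is $0$ if $\deg f<n$, and is $\int_Mf$ if $\deg f=n$. In particular, $\int_Mc_n=k$.
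\end{theo}

\begin{theo}[\cite{PT,GS}]\label{t22}
We have $N_i=N_{n-i}$, so $n$ is even if $k$ is odd. Moreover,
\[
\int_Mc_1c_{n-1}=\sum_iN_i\Big(6i(i-1)+\frac{5n-3n^2}{2}\Big).
\]
\end{theo}

When $n=2m$, the symmetry of the $N_i$ turns this formula into
\begin{equation}\label{cong}
\int_Mc_1c_{n-1}=12\sum_{l>0}l^2N_{m+l}-km\equiv-km\pmod{12}.
\end{equation}

\begin{theo}[\cite{Ko,PT,J3}]\label{t23}
We have $k\geq2$. If $k=2$, then $n=1$ or $n=3$. If $n=5$, then $k\geq6$.
\end{theo}

\begin{theo}\label{t24}
The following hold.
\begin{enumerate}
\item \cite{MD,K} If $n\leq2$, the action is Hamiltonian. If $n=2$, then $M$ is a symplectic toric manifold and the circle acts through the torus.
\item \cite{MD,F} If $N_0>0$, the action is Hamiltonian.
\item \cite{GS,JT1} If $n=4$, $k=5$, and the action is Hamiltonian, then the weights are those of a linear action on $\CP^4$.
\end{enumerate}
\end{theo}

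We also use equivariant blow-ups in the following standard way.

\begin{lem}\label{l25}
Suppose that $n\geq2$ and that some fixed point has distinct weights. Then for every $j\geq0$ there is an action in dimension $2n$ with exactly $k+j(n-1)$ fixed points. It is non-Hamiltonian if the given action is.
\end{lem}

\begin{proof}
A small symplectic blow-up replaces a fixed point with distinct weights $w_1,\dots,w_n$ by $n$ isolated fixed points. The $i$-th has weights $w_i$ and $w_l-w_i$ for $l\neq i$. These are distinct when $|w_i|$ is maximal, so we can repeat the operation. The action and the form are unchanged outside a ball, and $H^1(M;\R)$ injects into the cohomology of the complement of a ball. Hence a non-Hamiltonian action stays non-Hamiltonian.
\end{proof}

Finally, let $L$ be a lattice in $\R^n$ and let $\mathbb T=\R^n/L$. Let $\Delta\subset(\R^n)^*$ be defined by a locally finite set of affine inequalities $f\geq0$. At a point of $\Delta$, we call $df$ an \emph{active normal} if $f$ vanishes there. We say that $\Delta$ is \emph{unimodular} if the active normals at each point are part of a basis of $L$.

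\begin{theo}[{\cite[Theorem 1.3 and Section 2]{KL}}]\label{t26}
Let $\Delta$ be unimodular, and give $\Delta\times\mathbb T$ the standard action-angle form. Collapsing, over each point of $\Delta$, the subtorus generated by the active normals yields a symplectic toric manifold $Y_\Delta$.
\end{theo}

This construction is natural under isomorphisms of the data. The circle generated by $\hat\xi\in L$ fixes a point of $Y_\Delta$ exactly when $\hat\xi$ lies in the span of the active normals there. Over a vertex, its weights are the coordinates of $\hat\xi$ in the basis of active normals.

\section{Preliminaries}

Take the subalgebra of $H^*(M;\Q)$ generated by the Chern classes, and divide it by the radical of the pairing $(f,f')\mapsto\int_Mff'$. Call the quotient $A=A_0\oplus\dots\oplus A_n$. The integral is defined on $A$, and it makes $A_i$ dual to $A_{n-i}$.

\begin{lem}\label{l31}
Homogeneous polynomials that are linearly independent in $A$ define linearly independent functions on the fixed point set. In particular, $\dim A\leq k$.
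\end{lem}

\begin{proof}
Suppose that a non-trivial linear combination $f$ of them vanishes at every fixed point. Its top homogeneous part $f_j$ is non-zero in $A$, so $\int_Mf_jf'\neq0$ for some $f'$ of degree $n-j$. But Theorem \ref{t21} gives $\int_Mf_jf'=\sum_pf(p)f'(p)/e_p=0$.
\end{proof}

Let $\mathcal K$ be the $\lambda$-subring of $K(M)$ generated by $TM$. The Chern character defines a ring homomorphism $\ch\colon\mathcal K\to A$.

\begin{lem}\label{l32}
If $E\in\mathcal K$ and $\ch E\in A_n$, then $\int_M\ch E$ is an integer.
\end{lem}

\begin{proof}
Under the hypothesis, $\int_M\ch E=\int_M\ch E\cdot\mathrm{Td}(M)$. The latter is an integer by the index theorem \cite{AS}.
\end{proof}

\begin{lem}\label{l33}
If $k$ is odd and $n=2m$, there is an integer polynomial $W$ in the Chern classes, homogeneous of degree $m$, such that $\int_MW^2$ is odd.
\end{lem}

\begin{proof}
The middle Wu class is a polynomial in the Stiefel--Whitney classes, so it is the reduction of such a $W$. Its square is the top Stiefel--Whitney class, which is the reduction of $c_n$.
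\end{proof}

\section{Proof of the three cases in Theorem \ref{t11}}

In this section $k=3$ or $k=5$. By Theorem \ref{t22}, $n=2m$ for some $m\geq1$.

\begin{pro}\label{p41}
One of the three cases of Theorem \ref{t11} holds.
\end{pro}

\begin{proof}
By Lemma \ref{l43} below, $m\leq2$. If $m=1$, Theorem \ref{t24} gives case (1), since the toric manifold of a unimodular triangle is $\CP^2$.

Let $m=2$. By \eqref{cong}, $\int_Mc_1c_3\neq0$, and by Lemma \ref{l33}, $A_2\neq0$. Thus $A_0,\dots,A_4$ are all non-zero, and $k=5$ by Lemma \ref{l31}. If the action is Hamiltonian, Theorem \ref{t24} gives case (2). Otherwise $N_0=N_4=0$. By Lemma \ref{l31} and Theorem \ref{t21}, the functions $1$ and $c_1$ span an isotropic plane for the form $\sum_pf(p)f'(p)/e_p$ on $\R^5$. Hence at least two of the $e_p$ are positive and at least two are negative. The number of negative ones is $N_1+N_3=2N_1$. Therefore $N_1=N_3=1$ and $N_2=3$, which is case (3).
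\end{proof}

\begin{lem}\label{l42}
If $m\geq3$, then $A_j\neq0$ for some $j$ with $1<j<m$.
\end{lem}

\begin{proof}
Suppose not. Then in $A$ we have $c_1^2=0$ and $c_j=0$ for $1<j<m$. So every monomial of degree $m$ other than $c_m$ vanishes, and $\int_Mc_m^2$ is odd by Lemma \ref{l33}. Put $E=TM-\det TM-(n-1)$. By Newton's identities, $\ch E$ is $\pm c_m/(m-1)!$ plus terms of higher degree. Hence $\ch(E^2)=c_m^2/((m-1)!)^2$. Since $(m-1)!$ is even, this contradicts Lemma \ref{l32}.
\end{proof}

\begin{lem}\label{l43}
We have $m\leq2$.
\end{lem}

\begin{proof}
Suppose that $m\geq3$, and take $j$ from Lemma \ref{l42}. Then $A$ is non-zero in the five degrees $0,j,m,n-j,n$, so by Lemma \ref{l31} it vanishes in all others. In particular $A_1=0$, and \eqref{cong} shows that $12$ divides $m$.

The Chern character of $\gamma^i(TM-n)\in\mathcal K$ has lowest term $c_i$. Substituting these classes into $W$ gives $E\in\mathcal K$ with
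\[
\ch E=E_m+E_{n-j}+E_n,\qquad E_i\in A_i,\quad E_m=W.
\]
Let $f$ be the polynomial of degree at most $2$ with $f(3^i)=2^{i-1}$ for $i=m,n-j,n$. The $2$-adic valuation of $3^d-1$ is at most $2+\lfloor\log_2d\rfloor$. So each denominator in Lagrange's formula for $f$ has valuation at most $4+2\lfloor\log_2m\rfloor$, which is at most $m-1$ because $m\geq12$. Hence $lf$ has integer coefficients for some odd $l$.

The Adams operation $\psi^t$ multiplies $E_i$ by $t^i$, and $2\lambda^2E=E^2-\psi^2E$. Therefore
\[
\ch\big(l\,\lambda^2E+(lf)(\psi^3)E\big)=\tfrac l2\,W^2 .
\]
This contradicts Lemmas \ref{l32} and \ref{l33}.
\end{proof}

\section{Preliminaries for the construction, part 1}

In this section we describe the fiber $F$ of our bundles and explain how caps are glued.

Let $g=2$ or $g=3$, and let $Q$ be a positive definite symmetric integer $g\times g$ matrix. Give $V=\R^g\times\R^g$ the coordinates $(x,\theta)$ and the form $\omega=\sum dx_i\wedge d\theta_i$. This form is integral on the lattice $\Lambda=Q\Z^g\times\Z^g$.

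Let $S$ be a round sphere with cylindrical coordinates $z\in[-\epsilon,\epsilon]$ and $\vartheta\in\R/\Z$, and with area form $dz\wedge d\vartheta$. Consider the rotations
\[
R_\kappa(z,\vartheta)=(z,\vartheta+\kappa),\qquad J(z,\vartheta)=(-z,-\vartheta).
\]
The rotations $J$ and $R_{1/2}$ generate a Klein four-group $K\subset\SO(3)$.

In the \emph{twisted case}, $g=2$ and $F=(V\times S)/\Lambda$. Here $\Lambda$ acts on $V$ by translations and on $S$ through the homomorphism
\[
\rho\colon\Lambda\to K,\qquad\rho(Q\delta,\nu)=J^{\delta_1}R_{\nu_1/2}.
\]
In the \emph{untwisted case}, $F=V/\Lambda$. We write all formulas for the twisted case. For the untwisted case, delete $S$, $z$, $\vartheta$, the rotations, and all conditions on $\rho$ or on parity, and put $\kappa=0$.

Fix a non-zero $\xi\in\Z^g$ with $\xi_1$ even. The circle $\R/\Z$ acts on $F$ by $\theta\mapsto\theta+t\xi$. It preserves the product form $\omega_F$ and has no fixed points. Let $G$ be the group of pairs $(\Phi,R)\in\Sp(V)\times\SO(3)$ such that
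\[
\Phi\Lambda=\Lambda,\qquad\Phi(0,\xi)=(0,\xi),\qquad R\rho(\lambda)R^{-1}=\rho(\Phi\lambda)\ \text{ for all }\lambda\in\Lambda.
\]
Then $G$ acts on $F$ by equivariant symplectomorphisms.

\begin{Definition}
We say that $\xi$ \textbf{splits} if there is an $\omega$-orthogonal decomposition $\Lambda=\Lambda_0\oplus\Lambda_1$ with the following properties.
\begin{enumerate}
\item $\Lambda_0$ has a basis $\zeta,\eta$ with $\omega(\eta,\zeta)=1$ and $(0,\xi)\in\Z\zeta$.
\item $\ker\rho$ is $\Lambda_0+2\Lambda$ or $\Lambda_1+2\Lambda$.
\end{enumerate}
\end{Definition}

\begin{lem}\label{l52}
If $\xi$ splits, every element of $G$ has a positive power in $[G,G]$.
\end{lem}

\begin{proof}
The centralizer of $K$ in $\SO(3)$ is $K$, and every automorphism of $K$ is induced by a rotation. So the map $(\Phi,R)\mapsto\Phi$ has finite kernel, and its image $G'$ consists of all $\Phi\in\Sp(\Lambda)$ that fix $\zeta$ and preserve $\ker\rho$. It suffices to prove the claim for $G'$. Note that $\Sp(\Lambda_1)\subset G'$.

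Each element of $G'$ acts on $\zeta^\perp/\Z\zeta\cong\Lambda_1$. It is therefore the product of an element of $\Sp(\Lambda_1)$ and a map
\[
T_{u,j}\colon\quad\zeta\mapsto\zeta,\quad\eta\mapsto\eta+u+j\zeta,\quad\lambda\mapsto\lambda+\omega(\lambda,u)\zeta\quad(\lambda\in\Lambda_1),
\]
where $u\in\Lambda_1$ and $j\in\Z$. These maps satisfy
\[
T_{u,j}T_{u',j'}=T_{u+u',\,j+j'+\omega(u',u)},
\]
and $T_{u,j}\in G'$ whenever $u\in2\Lambda_1$.

We now pass to the abelianization of $G'$. The commutator of $T_{u,0}$ and $T_{u',0}$ is $T_{0,2\omega(u',u)}$, so $T_{0,1}$ has finite order there. The element $-1\in\Sp(\Lambda_1)$ conjugates $T_{u,0}$ to its inverse, so each $T_{u,0}\in G'$ has finite order there too. Finally, $\Sp(\Lambda_1)$ has finite abelianization. For $g=2$ it is $\mathrm{SL}_2(\Z)$, whose abelianization is $\Z/12$. For $g=3$ it is a lattice in $\Sp_4(\R)$, so it has property (T) \cite[Chapter 1]{BHV}.
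\end{proof}

\begin{Definition}
Let $\tau\in G$. A \textbf{$\tau$-cap} is a compact, connected symplectic manifold with a symplectic circle action, whose boundary has a collar equivariantly symplectomorphic to
\[
\big(F\times(r_0,r_1]\times\R\big)\big/\big((p,r,\phi)\sim(\tau p,r,\phi+1)\big)
\]
with the form $\omega_F+dr\wedge d\phi$.
\end{Definition}

\begin{lem}\label{l54}
Suppose that $\xi$ splits, and let $C$ be a $\tau$-cap. Suppose that there are coprime positive integers $l_1,l_2$ such that each $\tau^{l_i}$ is a product of elements that have caps without fixed points. Then $C$ embeds equivariantly in a closed, connected symplectic manifold of the same dimension, whose circle action is symplectic, is not Hamiltonian, and has no fixed points outside $C$.
\end{lem}

\begin{proof}
By Lemma \ref{l52}, $\tau^l\in[G,G]$ for some $l>0$. Choose $j_1,j_2\geq0$ such that $l$ divides $1+j_1l_1+j_2l_2$. Then there are $\tau_i$-caps $C_1=C,C_2,\dots,C_s$ such that $\tau_1\cdots\tau_s\in[G,G]$ and $C_2,\dots,C_s$ have no fixed points.

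Let $\Sigma$ be a compact, connected, oriented surface of large genus with $s$ boundary circles, and choose an area form. Near each boundary circle choose coordinates $(r,\phi)$, with $\phi\in\R/\Z$ and $r$ increasing into $\Sigma$, in which the area form is $dr\wedge d\phi$.

The only relation in the standard presentation of $\pi_1(\Sigma)$ says that the product of the boundary loops is a product of commutators. Hence there is a flat $F$-bundle over $\Sigma$, with holonomy in $G$, which is given by $(p,r,\phi)\sim(\tau_ip,r,\phi+1)$ near the $i$-th boundary circle. The sum of $\omega_F$ and the area form is symplectic on the total space, and the circle acts on it symplectically without fixed points. The forms and the actions match those on the collars of the $C_i$, so we can attach the caps.

The resulting closed manifold contains $F$ as a compact invariant symplectic submanifold without fixed points. A moment map would have a critical point on $F$, so the action is not Hamiltonian.
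\end{proof}

\section{Preliminaries for the construction, part 2}

In this section we build caps from periodic polyhedra.

Call a pair $(B,\kappa)$ \emph{admissible} if $B$ is an integer $g\times g$ matrix, $QB$ is symmetric and positive semidefinite, $B_{12}$ is even, and $4\kappa$ is an integer congruent to $B_{11}$ modulo $2$. Then $BQ^{-1}$ is also symmetric and positive semidefinite. Define
\[
\tau_{B,\kappa}(x,\theta,s)=(x,\ \theta+BQ^{-1}x,\ R_\kappa s),\qquad s\in S.
\]
The linear part sends $(Q\delta,\nu)$ to $(Q\delta,\nu+B\delta)$, and $R_\kappa JR_\kappa^{-1}=R_{B_{11}/2}J$. Hence $\tau_{B,\kappa}\in G$. This element depends on $\kappa$ only modulo $1$, and
\begin{equation}\label{add}
\tau_{B,\kappa}\,\tau_{B',\kappa'}=\tau_{B+B',\kappa+\kappa'}.
\end{equation}

For $\delta\in\Z^g$, define an affine function on $\R^g\times\R\times\R$ by
\[
f_\delta(x,z,h)=h-\langle B\delta,x\rangle+(-1)^{\delta_1}\kappa z+\tfrac12\langle\delta,QB\delta\rangle .
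\]
Let $\Delta=\Delta_{B,\kappa}$ be the set where $|z|\leq\epsilon$ and all $f_\delta\geq0$. Equal functions $f_\delta$ are counted once. In the dual space, with coordinates $(\theta,\vartheta,\phi)$, let $L$ be the lattice generated by
\[
(\nu,\nu_1/2,0)\ \text{ for }\nu\in\Z^g,\qquad e=(0,1,0),\qquad(0,\kappa,1).
\]
The normals of $\Delta$ are $\pm e$ and $n_\delta=(-B\delta,(-1)^{\delta_1}\kappa,1)$. They lie in $L$ by admissibility. The vector $\hat\xi=(\xi,0,0)$ also lies in $L$. Deleting the middle coordinate identifies $L/\Z e$ with $\Z^g\times\Z$.

\begin{lem}\label{l61}
If $\Delta$ is unimodular, then $\Z^g$ acts freely and properly on $Y_\Delta$, preserving the form and commuting with the circle generated by $\hat\xi$. The quotient contains a $\tau_{B,\kappa}$-cap, and all its fixed points lie in this cap.
\end{lem}

\begin{proof}
Put $q(x)=\frac12\langle x,BQ^{-1}x\rangle\geq0$, and introduce the coordinates
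\[
r=h-q(x),\qquad\theta'=\theta+\phi\,BQ^{-1}x.
\]
Since $BQ^{-1}$ is symmetric, the action-angle form is
\begin{equation}\label{form}
\begin{split}
\sum dx_i\wedge d\theta_i+dz\wedge d\vartheta&+dh\wedge d\phi\\
&=\sum dx_i\wedge d\theta'_i+dz\wedge d\vartheta+dr\wedge d\phi .
\end{split}
\end{equation}
We also have
\begin{equation}\label{fdelta}
f_\delta=r+q(x-Q\delta)+(-1)^{\delta_1}\kappa z .
\end{equation}

Let $\gamma\in\Z^g$ act by $x\mapsto x+Q\gamma$ and $(z,\vartheta)\mapsto(-1)^{\gamma_1}(z,\vartheta)$, fixing $r$, $\theta'$, and $\phi$. This action preserves \eqref{form}, and $f_{\delta+\gamma}\circ\gamma=f_\delta$. In the original coordinates, $\gamma$ is affine in $(x,z,h)$, and on the angles it is the linear map
\[
(\theta,\vartheta,\phi)\mapsto(\theta-\phi B\gamma,\ (-1)^{\gamma_1}\vartheta,\ \phi).
\]
This map sends $n_\delta$ to $n_{\delta+\gamma}$, preserves $L$, and fixes $\hat\xi$. So $\Z^g$ acts on $Y_\Delta$ by equivariant symplectomorphisms. The action is free and proper because its action on $x$ is.

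Fix $r_1>r_0=|\kappa|\epsilon$, and let $C\subset Y_\Delta/\Z^g$ be the set where $r\leq r_1$. It is connected. It is compact because $x$ may be taken in a compact fundamental domain, where $f_0\geq0$ bounds $r$ from below.

By \eqref{fdelta}, no $f_\delta$ vanishes where $r>r_0$. In that region, collapsing the circle generated by $e$ over $z=\pm\epsilon$ produces $S$. Dividing by $\Z^g$ and by the vectors $(\nu,\nu_1/2,0)$ then produces $F$, with coordinates $(x,\theta',z,\vartheta)$. The last generator $(0,\kappa,1)$ of $L$ acts by $(p,r,\phi)\mapsto(\tau_{B,\kappa}p,r,\phi+1)$. By \eqref{form}, this gives the required collar, and there are no fixed points with $r>r_0$.
\end{proof}

Matrices of rank one give caps without fixed points. For a primitive $v\in\Z^g$, write $Qv=dw$ with $w$ primitive and $d>0$, and put $B_v=vw^{T}$. Then $QB_v=d\,ww^T$, and $B_v/\langle v,w\rangle$ is the $Q$-orthogonal projection onto $\R v$.

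\begin{lem}\label{l62}
Suppose that $\xi\notin\R v$. In the twisted case, suppose also that one of the following holds.
\begin{enumerate}
\item $\kappa=0$ and $v_1$ is even.
\item $\kappa=-1/4$, $v_1$ is odd, $w\equiv(1,0)\pmod2$, and $\epsilon<d$.
\end{enumerate}
Then $\tau_{B_v,\kappa}$ has a cap without fixed points.
\end{lem}

\begin{proof}
The pair $(B_v,\kappa)$ is admissible, and $f_\delta$ depends only on $j=\langle w,\delta\rangle$:
\[
f_\delta=h-j\langle v,x\rangle+(-1)^j\kappa z+dj^2/2 .
\]
Its second differences in $j$ are at least $d-4|\kappa|\epsilon>0$. So the inequalities are locally finite, and at a point of $\Delta$ they are active for at most two values of $j$, which are consecutive. The corresponding normals have images $(-jv,1)$ and $(-(j+1)v,1)$ in $L/\Z e$. These are part of a basis since $v$ is primitive. Hence $\Delta$ is unimodular. All normals lie in $\R v\times\R\times\R$, which does not contain $\hat\xi$. Now apply Lemma \ref{l61}.
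\end{proof}

The fixed points will come from $B=I$. In this case the inequalities are locally finite by \eqref{fdelta}. Put
\[
H_z(\delta)=\tfrac12\langle\delta,Q\delta\rangle+(-1)^{\delta_1}\kappa z.
\]
Suppose that $H_z$ extends from $\Z^g$ to a convex, piecewise affine function whose maximal domains of linearity are lattice polytopes. We call these the \emph{cells at level $z$}. For $|z|\leq\epsilon$, the point $(x,z,h)$ lies in $\Delta$ exactly when the affine function $\langle\,\cdot\,,x\rangle-h$ lies below $H_z$. The set of $\delta$ with $f_\delta=0$ is then empty, or is the set of lattice points in a face of a cell. Each cell arises in this way from exactly one point $(x,z,h)$.

The polyhedron $\Delta_{I,\kappa}$ contains no line, so each of its faces contains a vertex. Therefore, if it is unimodular and the weights over all vertices are non-zero, the fixed points of the cap correspond to the $\Z^g$-orbits of vertices.

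\section{The untwisted case}

\begin{pro}\label{p71}
There are compact, connected symplectic manifolds with non-Hamiltonian symplectic circle actions as follows.
\begin{enumerate}
\item The dimension is $6$ and there are two fixed points, one with weights $\{2,1,-3\}$.
\item The dimension is $8$ and there are six fixed points, one with weights $\{1,2,-1,-2\}$.
\end{enumerate}
\end{pro}

\begin{proof}
For $g=2$ and $g=3$ respectively, take
\begin{equation}\label{Q}
Q=\begin{pmatrix}2&-1\\-1&3\end{pmatrix},\qquad
Q=\begin{pmatrix}3&-1&-1\\-1&4&-1\\-1&-1&4\end{pmatrix},
\end{equation}
with $\xi=(2,3)$ and $\xi=(1,3,2)$. Then $Q\xi$ is $(1,7)$ or $(-2,9,4)$, so $\langle\delta,Q\xi\rangle=1$ for some $\delta\in\Z^g$. The vectors $\zeta=(0,\xi)$ and $\eta=(Q\delta,0)$ have $\omega(\eta,\zeta)=1$, so they span an orthogonal summand of $\Lambda$. Thus $\xi$ splits. The result follows from Lemma \ref{l54} together with Lemmas \ref{l72} and \ref{l73} below.
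\end{proof}

\begin{lem}\label{l72}
There is a $\tau_{I,0}$-cap with $g!$ fixed points. They are indexed by the permutations $\sigma$ of $\{1,\dots,g\}$, and have weights
\[
\xi_{\sigma(1)},\quad\xi_{\sigma(2)}-\xi_{\sigma(1)},\quad\dots,\quad\xi_{\sigma(g)}-\xi_{\sigma(g-1)},\quad-\xi_{\sigma(g)}.
\]
\end{lem}

\begin{proof}
For both matrices,
\[
\langle\delta,Q\delta\rangle=\delta_1^2+2\sum_{i>1}\delta_i^2+\sum_{i<j}(\delta_i-\delta_j)^2 .
\]
Replace each square by the piecewise affine interpolation of $t^2$ at the integers. The result is convex, and its cells are cut out by the hyperplanes $\delta_i\in\Z$ and $\delta_i-\delta_j\in\Z$. They are the translates of the $g!$ unimodular simplices with vertices
\[
0,\quad\mathbf e_{\sigma(1)},\quad\mathbf e_{\sigma(1)}+\mathbf e_{\sigma(2)},\quad\dots,\quad\mathbf e_{\sigma(1)}+\dots+\mathbf e_{\sigma(g)},
\]
where the $\mathbf e_i$ are the standard basis vectors. So $\Delta$ is unimodular, with $g!$ orbits of vertices. Writing $(\xi,0)$ in terms of the normals $(-\delta,1)$ of such a simplex gives the stated weights, and none of them is zero.
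\end{proof}

\begin{lem}\label{l73}
The element $\tau_{I,0}^{\,l}$ is a product of elements that have caps without fixed points for $l=3,7$ if $g=2$, and for $l=33,10$ if $g=3$.
\end{lem}

\begin{proof}
For $g=2$ we use the following vectors.
\begin{equation}\label{table}
\begin{array}{c|cccc}
v&(0,1)&(3,1)&(2,1)&(1,-3)\\ \hline
w&(-1,3)&(1,0)&(3,1)&(1,-2)\\
d&1&5&1&5
\end{array}
\end{equation}
They satisfy
\begin{equation}\label{sums}
B_{(0,1)}+B_{(3,1)}=3I,\qquad B_{(2,1)}+B_{(1,-3)}=7I.
\end{equation}
For $g=3$, the vectors $(1,0,0)$, $(1,3,0)$, $(5,4,11)$ are $Q$-orthogonal, with $\langle v,w\rangle=3,33,11$. So are $(0,1,-1)$, $(1,1,1)$, $(-4,1,1)$, with $\langle v,w\rangle=2,5,10$. Adding the projections gives
\begin{align*}
11B_{(1,0,0)}+B_{(1,3,0)}+3B_{(5,4,11)}&=33I,\\
5B_{(0,1,-1)}+2B_{(1,1,1)}+B_{(-4,1,1)}&=10I.
\end{align*}
None of these vectors is parallel to $\xi$. Apply \eqref{add} and Lemma \ref{l62}.
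\end{proof}

\section{The twisted case}

In this section $Q$ is the $2\times2$ matrix in \eqref{Q} and $\tau=\tau_{I,1/4}$. The caps have dimension $8$.

\begin{pro}\label{p81}
For any distinct positive integers $a$ and $b$, some compact, connected symplectic $8$-manifold has a non-Hamiltonian symplectic circle action with exactly five fixed points and weights \eqref{weights}.
\end{pro}

\begin{proof}
Speeding up the circle multiplies all weights by the same integer, so we may assume that $a$ and $b$ are coprime. The list \eqref{weights} is unchanged if we replace $b$ by $-b$ or exchange $a$ and $b$. By the first move, we arrange that $a\equiv b\pmod4$ if both are odd. By the second, we arrange that $5\nmid3a-b$. This is possible because if $5$ divided both $3a-b$ and $3b-a$, it would divide $a$ and $b$.

Put $\xi=(2a,a+b)$, and take $\epsilon$ slightly larger than $1$. The result follows from Lemma \ref{l54} together with Lemmas \ref{l82}, \ref{l83}, and \ref{l84} below.
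\end{proof}

\begin{lem}\label{l82}
The vector $\xi$ splits, and it is not parallel to any $v$ in \eqref{table}.
\end{lem}

\begin{proof}
Let $\xi'=\xi$ if $a+b$ is odd, and $\xi'=\xi/2$ otherwise. Then $\xi'$ is primitive, and modulo $2$ it is $(0,1)$ or $(1,1)$ respectively. Since $\det Q=5$ and $Q\xi=(3a-b,a+3b)$, the vector $Q\xi'$ is also primitive. So $\xi$ is not parallel to $(3,1)$ or $(1,-3)$. It is not parallel to $(0,1)$ or $(2,1)$, because $ab\neq0$.

Choose $\delta'\in\Z^2$ with $\langle\delta',Q\xi'\rangle=1$, and put $\delta=\xi'+(1-\langle\xi',Q\xi'\rangle)\delta'$. Then $\langle\delta,Q\xi'\rangle=1$. Also $\delta\equiv\xi'\pmod2$, since $\langle\xi',Q\xi'\rangle$ is odd. Let $\Lambda_0$ be spanned by $\zeta=(0,\xi')$ and $\eta=(Q\delta,0)$, and let $\Lambda_1$ be its orthogonal complement. Since $\omega(\eta,\zeta)=1$, we have $\Lambda=\Lambda_0\oplus\Lambda_1$.

The kernel of $\rho$ consists of the vectors $\lambda=(Q\gamma,\nu)$ with $\gamma_1$ and $\nu_1$ even. If $\xi'\equiv(0,1)$, this is $\Lambda_0+2\Lambda$. If $\xi'\equiv(1,1)$, then $Q\xi'\equiv Q\delta\equiv(1,0)$, so $\omega(\lambda,\zeta)\equiv\gamma_1$ and $\omega(\eta,\lambda)\equiv\nu_1$ modulo $2$. In that case the kernel is $\Lambda_1+2\Lambda$.
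\end{proof}

\begin{lem}\label{l83}
If $\epsilon<5$, then $\tau^3$ and $\tau^7$ are products of elements that have caps without fixed points.
\end{lem}

\begin{proof}
In \eqref{table}, the vectors $(0,1)$ and $(2,1)$ satisfy condition (1) of Lemma \ref{l62} with $\kappa=0$. The vectors $(3,1)$ and $(1,-3)$ satisfy condition (2) with $\kappa=-1/4$. Since $3/4\equiv7/4\equiv-1/4\pmod1$, the claim follows from \eqref{add} and \eqref{sums}.
\end{proof}

\begin{lem}\label{l84}
If $\epsilon>1$ is close enough to $1$, there is a $\tau$-cap with exactly five fixed points and weights \eqref{weights}.
\end{lem}

\begin{proof}
We find the cells of
\[
H_z(\delta)=\Big(\tfrac12\delta_1^2+\tfrac14(-1)^{\delta_1}z\Big)+\delta_2^2+\tfrac12(\delta_1-\delta_2)^2 .
\]
The element $(1,0)\in\Z^2$ reverses $z$. So it suffices to treat $z\geq0$, and to count cells modulo the group $\Gamma=2\Z\times\Z$.

The lines $\delta_2\in\Z$ and $\delta_1-\delta_2\in\Z$ cut the plane into translates of the parallelogram $P$ with vertices $(-1,0),(0,0),(0,1),(1,1)$. Modulo $\Gamma$ there are two of them, $P$ and $P'=P+(1,0)$. The first summand of $H_z$ has second difference $1-(-1)^iz$ at $\delta_1=i$. Interpolating each summand, we find the cells for $z\leq1$.
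\begin{enumerate}
\item For $0\leq z<1$, each parallelogram is cut into two cells by its diagonal on which $\delta_1$ is constant.
\item For $z=1$, the parallelogram $P'$ is cut in the same way, but $P$ is a single cell.
\end{enumerate}

For $z>1$, cut $P'$ as before and cut $P$ along its other diagonal, from $(-1,0)$ to $(1,1)$. Interpolate $H_z$ on the resulting $\Gamma$-invariant triangulation. The interpolation is strictly convex across the new diagonals, because
\[
H_z(0,0)+H_z(0,1)-H_z(-1,0)-H_z(1,1)=z-1>0 .
\]
Across every other edge it is strictly convex at $z=1$. Translation by $\Gamma$ changes $H_z$ by an affine function, so these are finitely many open conditions. They persist for $1<z\leq\epsilon$ if $\epsilon$ is close enough to $1$. The triangles are then the cells at those levels.

All of the triangles above are unimodular. So the three normals of each, together with $e$, form a basis of $L$. The four normals of $P$ also form a basis, since they include the normals of a triangle and
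\[
n_{(0,0)}+n_{(0,1)}-n_{(-1,0)}-n_{(1,1)}=e .
\]
Hence $\Delta$ is unimodular. A vertex needs four active normals, so there are exactly five orbits of vertices. One comes from $P$ at level $1$, and four come from the triangles at level $\epsilon$, where $-e$ is active.

To find the weights, write $\hat\xi=\sum y_\delta n_\delta+y(-e)$, where $\delta$ runs over the vertices of the cell and the last term is absent for $P$. This means
\[
\sum y_\delta=0,\qquad\sum y_\delta\,\delta=-(2a,a+b),\qquad y=\tfrac14\sum(-1)^{\delta_1}y_\delta ,
\]
with $y=0$ for $P$. The solutions are as follows.
\[
\begin{array}{l|l|c}
\text{vertices }\delta&y_\delta&y\\ \hline
(0,0),\ (1,0),\ (1,1)&2a,\ b-a,\ -a-b&a\\
(1,0),\ (1,1),\ (2,1)&a+b,\ a-b,\ -2a&-a\\
(-1,0),\ (0,0),\ (1,1)&a-b,\ 2b,\ -a-b&b\\
(-1,0),\ (0,1),\ (1,1)&a+b,\ -2b,\ b-a&-b\\
(-1,0),\ (0,0),\ (0,1),\ (1,1)&a,\ b,\ -b,\ -a&
\end{array}
\]
These are the weights \eqref{weights}. None of them is zero, so the cap of Lemma \ref{l61} has exactly these five fixed points.
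\end{proof}

\begin{thebibliography}{BHV}

\bibitem[AA]{AA} J. F. Adams and M. F. Atiyah, \emph{$K$-theory and the Hopf invariant}, Quart. J. Math. Oxford 17 (1966), 31--38.

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.

\bibitem[AS]{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968), 546--604.

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BV]{BV} N. Berline and M. Vergne, \emph{Classes caract\'eristiques \'equivariantes. Formule de localisation en cohomologie \'equivariante}, C. R. Acad. Sci. Paris 295 (1982), 539--541.

\bibitem[E]{E} P. Engel, \emph{Complex structures on $S^6$}, arXiv:2609.38442.

\bibitem[F]{F} K. E. Fel'dman, \emph{Hirzebruch genus of a manifold supporting a Hamiltonian circle action}, Russian Math. Surveys 56 (2001), 978--979.

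\bibitem[GS]{GS} L. Godinho and S. Sabatini, \emph{New tools for classifying Hamiltonian circle actions with isolated fixed points}, Found. Comput. Math. 14 (2014), arXiv:1206.3195.

\bibitem[J1]{J1} D. Jang, \emph{Symplectic periodic flows with exactly three equilibrium points}, Ergodic Theory Dynam. Systems 34 (2014), arXiv:1210.0458.

\bibitem[J2]{J2} D. Jang, \emph{Circle actions on almost complex manifolds with isolated fixed points}, J. Geom. Phys. 119 (2017), arXiv:1510.00952.

\bibitem[J3]{J3} D. Jang, \emph{Lower bound on the number of fixed points for circle actions on 10-dimensional almost complex manifolds}, arXiv:2411.03242.

\bibitem[JT1]{JT1} D. Jang and S. Tolman, \emph{Hamiltonian circle actions on eight dimensional manifolds with minimal fixed sets}, Transform. Groups 22 (2017), arXiv:1408.6580.

\bibitem[JT2]{JT2} D. Jang and S. Tolman, \emph{Non-Hamiltonian actions with fewer isolated fixed points}, arXiv:2007.12592.

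\bibitem[K]{K} Y. Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. 141 (1999), no. 672.

\bibitem[KL]{KL} Y. Karshon and E. Lerman, \emph{Non-compact symplectic toric manifolds}, SIGMA 11 (2015), 055.

\bibitem[Ko]{Ko} C. Kosniowski, \emph{Holomorphic vector fields with simple isolated zeros}, Math. Ann. 208 (1974), 171--173.

\bibitem[LL]{LL} P. Li and K. Liu, \emph{Some remarks on circle action on manifolds}, Math. Res. Lett. 18 (2011), arXiv:1008.4826.

\bibitem[MD]{MD} D. McDuff, \emph{The moment map for circle actions on symplectic manifolds}, J. Geom. Phys. 5 (1988), 149--160.

\bibitem[Mu]{Mu} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. 24 (1972), 239--272.

\bibitem[PT]{PT} \'A. Pelayo and S. Tolman, \emph{Fixed points of symplectic periodic flows}, Ergodic Theory Dynam. Systems 31 (2011), arXiv:1003.4787.

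\bibitem[Th]{Th} W. P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976), 467--468.

\bibitem[T]{T} S. Tolman, \emph{Non-Hamiltonian actions with isolated fixed points}, Invent. Math. 210 (2017), arXiv:1510.02829.

\bibitem[V]{V} J. Viaclovsky, \emph{A two-parameter family of complex structures on $S^6$}, arXiv:2609.33785.

\bibitem[W]{W} M. Wiemeler, \emph{On circle actions with exactly three fixed points}, arXiv:2303.15396.

\end{thebibliography}

\end{document}
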